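# Robust Linear Classification Under Unknown Polynomial Generative Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We propose a weighting method for fitting a linear classifier when an adversary has replaced a fraction $\eta$ of the sample, covariates and labels alike. Polynomial time methods with error nearly linear in $\eta$ have so far needed a regular covariate distribution, such as a log-concave law or the uniform law on the cube. We allow the covariates to be any polynomial map, of degree $s$, of hidden bits and Gaussian variables whose density is at most $e^K$ times the standard one. The map and the density are unknown, and the covariates may be singular. The method returns a halfspace with error $\eta\{Cs(K+\log(1/\eta))\}^{Cs}$, and the degree of its polynomial running time does not depend on $s$ or $K$. The model includes Gaussian mixtures, arbitrary selection bias and all distributions of high min-entropy on the cube. A special case answers a question of Diakonikolas, Kane, Kontonis, Liu and Zarifis (2024) on polynomial threshold functions. Under the exponential time hypothesis, no polynomial time method that returns a halfspace attains error $O(\eta)$ throughout the model.

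## 1 Introduction

We study linear classification from contaminated data when little is known about the covariates. Our method repeatedly moves a candidate classifier towards a weighted average of the observations it gets wrong. The weights start at one and are reduced only when those observations show heavy tails. The main task is to prove that little weight is lost, whatever the dimension.

Let $\Omega=\{\pm1\}^{n_1}\times\mathbb R^{n_2}$, and let $\mu$ be the product of the uniform and standard Gaussian measures on it. Fix an integer $s\ge1$ and a number $K\ge0$. We call $X\in\mathbb R^N$ an **$(s,K)$-source** if $X=\varphi(\omega)$, where

- each coordinate of $\varphi$ is a polynomial of degree at most $s$, and
- the seed $\omega$ has a density at most $e^K$ with respect to $\mu$.

The seed is not observed. Its dimension, its density and the map $\varphi$ are unknown.

The true label is $\operatorname{sign}\langle w^*,X\rangle$, with $\operatorname{sign}0=1$. A constant coordinate supplies an intercept. After $M$ independent labelled observations are drawn, an adversary inspects them and replaces at most $\eta M$ of them arbitrarily. This is the nasty noise model of Bshouty et al. (2002). We assume that, for a known $B\ge1$,
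$$
|w^*|\le B,\qquad P\big(|X|\le B,\ |\langle w^*,X\rangle|\ge1\big)\ge1-\eta. \tag{1}
$$
Only $\log B$ enters the running time, so (1) is a condition on numerical precision. Time is counted in arithmetic operations, comparisons and square roots. The letter $C$ denotes an absolute constant that may change between occurrences.

With no assumption on $X$, the method of Kearns and Li (1993) loses a factor nearly linear in $N$, and Daniely (2016) gave evidence that no constant factor is attainable. Work has therefore concentrated on special distributions. Klivans et al. (2009) and Awasthi et al. (2017) treated halfspaces through the origin under isotropic log-concave laws. Diakonikolas, Kane and Stewart (2018) obtained error $O(\eta)$ for all halfspaces under the Gaussian law. For label noise, constant factors are now known under log-concave laws; see Diakonikolas, Kane and Ma (2026) and Zheng (2026).

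For the uniform law on the cube, Chandrasekaran et al. (2026) obtained error $\eta^c$ with a small $c>0$. Diakonikolas, Iakovidis and Ma (2026) improved this to $O(\eta\log^5(1/\eta))$ with a classifier that is not a halfspace. Their analysis requires that projections of $X$ on subspaces of logarithmic dimension be rarely small. This already fails for $X=g_0g$, where $g_0$ is a Gaussian scalar and $g$ an independent Gaussian vector.

The best result we know for nonlinear maps concerns one known map, the vector of monomials of a standard Gaussian vector. Diakonikolas, Kane, Kontonis, Liu and Zarifis (2024) obtained error $O_{s,c}(\eta^{1-c})$ there for every $c>0$. They asked whether $\eta$ times a polylogarithmic factor is possible.

The present paper obtains such a bound for every source at once. A single procedure returns $\hat w$ with
$$
P\big(\operatorname{sign}\langle\hat w,X\rangle\ne\operatorname{sign}\langle w^*,X\rangle\big)\le\eta\,\{Cs(K+\log(1/\eta))\}^{Cs}
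$$
in time polynomial in $N$, $\log B$ and $1/\eta$. It never estimates the law of $X$. Our power of the logarithm is large, so for halfspaces on the uniform cube the gain is only that the output is a halfspace.

Several ingredients are known.

- Iterative downweighting comes from Klivans et al. (2009) and Diakonikolas et al. (2016).
- Trimming by leverage, with a determinant as potential, comes from Blum et al. (1998) and Dunagan and Vempala (2004).
- Sum-of-squares moment certificates are due to Barak et al. (2012). They were brought to robust estimation by Kothari et al. (2018) and Hopkins and Li (2018).
- Outlier removal has been combined with cutting planes under milder noise, for example by Cohen (1997) and Chen et al. (2020).
- Our random subcubes are those of Peres (2004).
- Our passage from sample to population is a dense model argument, as in Reingold et al. (2008).

The new step is Proposition 1, which bounds the total downweighting by a determinant computed on small random subcubes of the hidden seed space.

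Section 2 defines the score, the weights and the classifier. Section 3 gives examples of sources, and Section 4 states the theoretical properties. Section 5 treats polynomial classifiers, certification and a lower bound. Section 6 concludes. All proofs are in the Appendix.

## 2 The Outlyingness Score and the Weights

Denote the observed data by $(x_i,y_i)$, $i\le M$. The procedure has two tuning constants: a level $\Delta\in(0,1]$ with $\Delta M$ an integer, and a kurtosis bound $\kappa\ge8$. Put
$$
\gamma=\frac1{36B^2},\qquad H=N\log(1+B^2/\gamma),\qquad\Lambda=10H.
$$

### 2.1 The Outlyingness Score

A *pseudo-expectation* is a linear functional $\tilde E$ on polynomials of degree at most eight in $v\in\mathbb R^N$ such that
$$
\tilde E1=1,\qquad\tilde EP^2\ge0\ \ (\deg P\le4),\qquad\tilde E(1-|v|^2)P^2\ge0\ \ (\deg P\le3).
$$
Evaluation at a unit vector is an example. These functionals form a compact convex set described by semidefinite constraints of size $N^{O(1)}$, and the uniform law on the ball is an interior point. A linear objective can therefore be approximately maximized over them in polynomial time.

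The score of a standardized point $z$ is $r=\tilde E\langle v,z\rangle^4$. Since $|z|^2|v|^2-\langle v,z\rangle^2$ is a sum of squares, we have $0\le r\le|z|^4$.

### 2.2 The Weights

Let $A$ be a set of $\Delta M$ indices with $|x_i|\le B$. For a weight function $a:\mathbb R^N\to[0,1]$, write
$$
[F]_a=\frac1{|A|}\sum_{i\in A}a(x_i)F(x_i,y_i),\qquad\Sigma_a=\gamma I+[xx^\top]_a.
$$
Starting from $a\equiv1$, each round consists of the following steps.

1. Find $G$ with $G\Sigma_aG^\top=I$. Put $z(x)=Gx$ and $\bar a=a\,\mathbf 1\{|z|^2\le\Lambda\}$.
2. Find a pseudo-expectation whose score $r(x)=\tilde E\langle v,z(x)\rangle^4$ maximizes $[r]_{\bar a}$ up to an additive error of one.
3. If $[r]_{\bar a}\ge\kappa$, replace $a$ by $\bar a(1-r/\Lambda^2)$ and begin a new round.
4. Otherwise, if $\det\Sigma_{\bar a}<\frac12\det\Sigma_a$, replace $a$ by $\bar a$ and begin a new round.
5. Otherwise stop. Return $\bar a$ if $[1]_{\bar a}\ge1/2$, and **reject** if not.

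The labels play no part in these steps.

### 2.3 The Classifier

We run the ellipsoid method from the ball of radius $3B$ about the origin. At the current centre $w$ we proceed as follows.

1. List the indices with $|x_i|\le B$ and $y_i\langle w,x_i\rangle\le0$. If there are fewer than $\Delta M$, **return** $w$.
2. Otherwise let $A$ be the first $\Delta M$ of them and compute its weights $\bar a$. If that computation rejects, the whole procedure rejects.
3. Put $c=[yx]_{\bar a}$. Pass to the smallest ellipsoid containing the half $\{u:\langle c,u-w\rangle\ge0\}$ of the current one.

If $c=0$, or if $\lceil4N(N+1)\log(2B)\rceil$ cuts have been made, we declare **no fit**.

### 2.4 Choice of Tuning Constants

Write $\kappa_0(s,L)=(C_0sL)^{C_0s}$, where $C_0$ is an absolute constant fixed in the Appendix. For $\eta\le1/3$ we take
$$
L=K+\log(1/\eta),\qquad\kappa=8\kappa_0(s,L),\qquad\Delta=400\kappa\eta, \tag{2}
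$$
rounding $\Delta$ up to a multiple of $1/M$. If this exceeds one, the error bound is trivial. Upper bounds on $s$, $K$ and $\eta$ suffice.

## 3 Some Examples of Sources

### 3.1 Polynomial Generative Models

Every polynomial transformation of a Gaussian vector is a source with $K=0$. Examples are Wishart matrices, random matrices of low rank, and linear mixtures of independent exponential or Laplace variables. A vector whose coordinates each depend on at most $s$ hidden fair bits is an $(s,0)$-source. Such vectors can have atoms, can lie on algebraic varieties, and are conjectured to include pseudorandom distributions.

### 3.2 High Entropy and Selection Bias

Every law on $\{\pm1\}^N$ with min-entropy at least $N-K$ bits is a $(1,K)$-source. For these laws our bound replaces the dimension in the Kearns–Li factor by a polynomial in the entropy deficiency. Some dependence on $K$ is to be expected, because $K=N$ admits the hard distributions of Daniely (2016).

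Conditioning a source on an arbitrary event of probability $\alpha$ increases $K$ by only $\log(1/\alpha)$. The selection rule need not be known or simple.

### 3.3 Mixtures

A mixture of $k$ sources with parameters $(s,K)$ is an $(s+1,K+k)$-source. To see this, write $X=\sum_j\xi_j\varphi_j(\omega_j)$, where $\xi\in\{0,1\}^k$ indicates the component. The seed of that component has its own law, and the other seeds have their standard laws. The joint density is then at most $2^ke^K$.

In particular, any mixture of $k$ Gaussians gives error $\eta\,(k+\log(1/\eta))^{O(1)}$, with no condition on the mixing proportions or on separation. If the means have norm at most $R$ and the covariance eigenvalues lie in $[R^{-2},R^2]$, then every halfspace satisfies (1) with $B$ polynomial in $N$, $R$ and $1/\eta$.

## 4 Theoretical Properties of the Weighted Classifier

### 4.1 Validity on Arbitrary Data

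The first two results make no distributional assumption.

**Lemma 1.** *The weighting stops within $2\Lambda^2$ rounds, and Step 1 removes total weight at most $1/10$. Any returned weights satisfy*
$$
[\langle u,x\rangle^4]_{\bar a}\le8\kappa\,(u^\top\Sigma_{\bar a}u)^2\qquad\text{for all }u\in\mathbb R^N. \tag{3}
$$

Call an index $i$ a *fault* of $w^*$ unless $|x_i|\le B$ and $y_i\langle w^*,x_i\rangle\ge1$.

**Theorem 1.** *If some $w^*$ with $|w^*|\le B$ has fewer than $\Delta M/(128\kappa)$ faults, the procedure does not declare no fit.*

### 4.2 Retention of Weight

It remains to rule out rejection. The determinant of $\Sigma_a$ does not suffice for this, because its logarithm has a range proportional to $N$. The next result has no dimension in it. Expectations are under $\mu$.

**Proposition 1.** *Let $L\ge1$, $p\ge e^{-L}$ and $\lambda>0$. Let $h_1\ge\dots\ge h_{T+1}$ be measurable functions from $\Omega$ to $[0,1]$ with $Eh_1\le p$. For $t\le T$, let $z_t$ be a vector of polynomials of degree at most $s$, let $\tilde E_t$ be a pseudo-expectation, and put $r_t=\tilde E_t\langle v,z_t\rangle^4$. Suppose that*
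$$
E[h_tz_tz_t^\top]\preceq pI,\qquad E[h_tr_t]\ge\kappa_0(s,L)\,p,\qquad h_{t+1}\le h_t(1-\lambda r_t).
$$
*Then $\lambda\sum_{t\le T}E[h_tr_t]\le p/100$.*

**Theorem 2.** *Suppose the covariates are obtained from an i.i.d. sample of an $(s,K)$-source by replacing at most $\Delta M/100$ points. Let $L\ge\max\{1,K+\log(1/\Delta)\}$, $\kappa\ge8\kappa_0(s,L)$ and $M\ge(N\Lambda/\Delta)^C\log(2/\delta)$. With probability at least $1-\delta$, there is no set $A$ on which the weighting rejects.*

### 4.3 Error Rate and Running Time

**Theorem 3.** *Let $X$ be an $(s,K)$-source satisfying (1), and let the contamination rate be at most $\eta\le1/3$. Take*
$$
M\ge\{N\log(2B)/\eta\}^C\log(2/\delta)
$$
*and the tuning constants (2). With probability at least $1-\delta$, the procedure returns $\hat w$ with*
$$
P\big(\operatorname{sign}\langle\hat w,X\rangle\ne\operatorname{sign}\langle w^*,X\rangle\big)\le\eta\,\{Cs(K+\log(1/\eta))\}^{Cs}.
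$$
*Its running time is $\{MN\log(2B)\}^{O(1)}$, with an absolute exponent.*

The agnostic model is included. If the labels are arbitrary and $w^*$ misclassifies a proportion at most $\eta/2$ of the population, then the sample is $\eta$-contaminated with high probability.

## 5 Extending the Method to Other Scenarios

### 5.1 Polynomial Threshold Functions

A polynomial threshold function of degree $d$ is the sign of a polynomial of degree at most $d$. It is a halfspace in polynomial features, and these features again form a source.

**Corollary 1.** *Let the covariates be standard Gaussian in $\mathbb R^n$ (with $K=0$), or have any law on $\{\pm1\}^n$ with min-entropy at least $n-K$. Under contamination $\eta$, polynomial threshold functions of degree $d$ can be learned with error $\eta\{Cd(K+\log(1/\eta))\}^{Cd}$ in time $(n^d\log(2/\delta)/\eta)^{O(1)}$. The output is a polynomial threshold function of degree $d$.*

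The Gaussian case answers the question recalled in Section 1.

### 5.2 Certifying the Fit

Since Theorem 1 holds for all data, the procedure can certify its own answer, in the spirit of testable learning. The tester of Slot et al. (2024) for polynomial threshold functions attains additive error $\varepsilon$, but the exponent of its running time grows with $1/\varepsilon$.

**Corollary 2.** *Given $d$, $K$, $\varepsilon$ and $M$ labelled points of $\{\pm1\}^n$, with $\varepsilon M$ a positive integer, an algorithm running in time $(Mn^d)^{O(1)}$ either rejects or returns a polynomial threshold function of degree $d$ with training error at most*
$$
\varepsilon+\mathrm{opt}\cdot\{Cd(K+\log(e/\mathrm{opt}))\}^{Cd}.
$$
*Here $\mathrm{opt}$ is the least training error in the class, and the second term is zero if $\mathrm{opt}=0$. If the points are i.i.d. with min-entropy at least $n-K$ and $M\ge(n^d/\varepsilon)^C\log(2/\delta)$, it rejects with probability at most $\delta$, whatever the labels.*

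### 5.3 The Need for a Growing Factor

Some growing factor in Theorem 3 is unavoidable, even for $K=0$ and fixed $s$.

**Proposition 2.** *Assume that 3SAT on $v$ variables has no randomized algorithm running in time $2^{o(v)}$. Then there is an $s$ for which no algorithm, running in time polynomial in $N$, $\log B$ and $1/\eta$, returns a halfspace of error $O(\eta)$ with probability $3/4$ for all $(s,0)$-sources.*

## 6 Conclusion

Nearly linear error under adversarial contamination does not require the covariates to be log-concave, independent or nondegenerate. It is enough that they be generated by a polynomial of low degree from a seed of high entropy. That structure is used only in the analysis, and the procedure itself sees only the data.

We have not optimized the exponent in the error bound, which is about $100s$ in our proof. The method also solves large semidefinite programs, so its interest is at present theoretical. The best exponent remains open, as does the question of whether classifiers other than halfspaces can attain error $O_s(\eta)$ when $K=0$.

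## Appendix: Proofs

### A.1 Proof of Lemma 1

The matrices $\Sigma_a$ decrease and stay between $\gamma I$ and $(\gamma+B^2)I$. Hence $\log\det\Sigma_a$ falls by at most $H$ in total. By concavity of $\log\det$,
$$
\log\det\Sigma_a-\log\det\Sigma_{\bar a}\ge[\,|z|^2\mathbf 1\{|z|^2>\Lambda\}]_a\ge\Lambda([1]_a-[1]_{\bar a}).
$$
So Step 1 removes total weight at most $H/\Lambda=1/10$.

Step 3 keeps the weights nonnegative, because $r\le\Lambda^2$ wherever $\bar a>0$. Each use of it removes weight at least $1/\Lambda^2$. Step 4 is used at most $H/\log2$ times. This bounds the number of rounds.

At termination the maximum in Step 2 is at most $2\kappa$. Taking evaluations at unit vectors gives $[\langle u,x\rangle^4]_{\bar a}\le2\kappa(u^\top\Sigma_au)^2$. The eigenvalues of $G\Sigma_{\bar a}G^\top$ are at most one and have product at least $1/2$. Thus $\Sigma_a\preceq2\Sigma_{\bar a}$, and (3) follows. ∎

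### A.2 Proof of Theorem 1

Let $\mathcal W$ be the ball of radius $1/B$ about $2w^*$. It lies in the initial ball. Consider any iteration at which weights are returned, and drop the subscript $\bar a$.

Fix $u\in\mathcal W$, and put $Z=y\langle u,x\rangle$ and $\sigma^2=[Z^2]$. We have $Z\ge1$ except at faults, which form a fraction $\tau<1/(128\kappa)$ of $A$. Hence
$$
\sigma^2\ge\tfrac12-\tau\ge\tfrac14\ge\gamma|u|^2.
$$
Then (3) gives $[Z^4]\le32\kappa\sigma^4$. By the Hölder and Cauchy–Schwarz inequalities,
$$
[\,|Z|\,]\ge\frac{\sigma^3}{[Z^4]^{1/2}}\ge\frac{\sigma}{\sqrt{32\kappa}},\qquad[Z_-]\le\sigma\sqrt\tau<\frac{\sigma}{2\sqrt{32\kappa}}.
$$
Therefore $\langle c,u\rangle=[\,|Z|\,]-2[Z_-]>0$, whereas $\langle c,w\rangle\le0$ by the choice of $A$.

It follows that $c\ne0$ and that every cut preserves $\mathcal W$. Each cut multiplies the volume by at most $e^{-1/(2N+2)}$. The initial volume is $(3B^2)^N$ times that of $\mathcal W$, so the limit on the number of cuts cannot be reached. ∎

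### A.3 Proof of Proposition 1

Write $f^{=j}$ for the part of degree $j$ in the Walsh–Hermite expansion of $f$, and $T_\rho f=\sum_j\rho^jf^{=j}$. For polynomials in $v$, write $P\preceq Q$ if $Q-P$ is a sum of squares. In degree at most eight this implies $\tilde EP\le\tilde EQ$. Substituting polynomials into a nonnegative quadratic form always gives a sum of squares.

We use two known facts.

**(F1)** For $q\ge2$ and $\rho^2\le1/(q-1)$, we have $\|T_\rho g\|_q\le\|g\|_2$ (hypercontractivity; see O'Donnell 2014).

**(F2)** For $g$ of degree at most $k$ on $\Omega$, the form $9^k(Eg^2)^2-Eg^4$ is a sum of squares of quadratic forms in the coefficients of $g$.

Barak et al. (2012) prove (F2) on the cube. Gaussian coordinates follow on replacing them by normalized sums of bits, since the cone of sums of squares is closed.

Take $m=\lceil(C_1sL)^8\rceil$ with $C_1$ a large absolute constant, and put $k=20s$ and $R=m^{4s}$.

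**Step 1: leverage on a small cube.** For $u\in\{\pm1\}^m$, let $\psi(u)\in\{\pm1\}^D$ list the multilinear monomials of degree at most $s$. Thus $D\le(m+1)^s$. Put $\vartheta=D^{-2D}$. For $J\subseteq\{\pm1\}^m$, define
$$
\Gamma_J=\sum_{u\in J}\psi(u)\psi(u)^\top,\qquad F(J)=\log\det(I+\Gamma_J/\vartheta),
$$
$$
\ell_J(u)=\psi(u)^\top(\vartheta I+\Gamma_J)^{-1}\psi(u).
$$
Since $\operatorname{tr}\Gamma_J\le2^mD$, we have
$$
0\le F(J)\le D\log(1+2^mD^{2D})\le3(m+1)^{3s}\le R.
$$
Concavity of $\log\det$ gives, for $J'\subseteq J$,
$$
F(J)-F(J')\ge\sum_{u\in J\setminus J'}\ell_J(u). \tag{4}
$$

The nonzero eigenvalues of $\Gamma_J$ are at least $\vartheta$. Indeed, choose $J_0\subseteq J$ indexing a basis of the span of the $\psi(u)$, $u\in J$. The Gram matrix of this basis has integer entries, determinant at least one and trace at most $D^2$. Its eigenvalues are therefore at least $D^{-2D}$. They are the nonzero eigenvalues of $\Gamma_{J_0}$, and $\Gamma_J\succeq\Gamma_{J_0}$ with the same range.

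On $J$, any polynomial $P$ of degree at most $s$ equals $\langle b,\psi\rangle$ for some $b$ in that range. Thus, for $u\in J$,
$$
P(u)^2\le\ell_J(u)\,b^\top(\vartheta I+\Gamma_J)b\le2\ell_J(u)\sum_{u'\in J}P(u')^2. \tag{5}
$$

**Step 2: the potential.** We embed the small cube randomly in $\Omega$, with all the following choices independent.

- For a binary coordinate $i$, set $(\omega_u)_i=\sigma_iu_{\pi(i)}$, where $\sigma_i$ is a uniform sign and $\pi(i)$ is uniform on $\{1,\dots,m\}$.
- For a Gaussian coordinate $i$, set $(\omega_u)_i=m^{-1/2}\sum_ju_jg_{ij}$, where the $g_{ij}$ are standard Gaussian.

Each $\omega_u$ has law $\mu$ and is linear in $u$. The pair $(\omega_u,\omega_{u'})$ has independent coordinate pairs, each with correlation $\rho=\langle u,u'\rangle/m$. Hence
$$
Ef(\omega_u)f(\omega_{u'})=\sum_j\rho^j\|f^{=j}\|_2^2. \tag{6}
$$
Take further independent variables $U_u$, uniform on $[0,1]$. For $h:\Omega\to[0,1]$, define
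$$
J_h=\{u:U_u\le h(\omega_u)\},\qquad\Phi(h)=EF(J_h)\in[0,R].
$$

Fix $t$ and drop it from the notation. Write $h'=h_{t+1}$, $J=J_h$, $q=\langle v,z\rangle$ and $Y=E[hr]=\tilde EE[hq^4]$. We shall prove
$$
\Phi(h)-\Phi(h')\ge100R\,\lambda Y/p. \tag{7}
$$
Summing (7) over $t$ proves the proposition.

Given the embedding and $J$, a point $u\in J$ is absent from $J_{h'}$ with probability $1-h'(\omega_u)/h(\omega_u)\ge\lambda r(\omega_u)$. By (4),
$$
\Phi(h)-\Phi(h')\ge\lambda\,E\sum_{u\in J}r(\omega_u)\ell_J(u). \tag{8}
$$

Now apply (5) to $u\mapsto q(\omega_u)$. This is an inequality between quadratic forms in $v$, so the difference of its sides is a sum of squares. Multiply it by $q(\omega_u)^2/\ell_J(u)$, sum over $u\in J$, and apply $\tilde E$. We obtain
$$
\sum_{u\in J}\frac{r(\omega_u)}{\ell_J(u)}\le2\tilde E\Big(\sum_{u\in J}q(\omega_u)^2\Big)^2. \tag{9}
$$

Put $f=hq^2$ and $b_j=\tilde E\|f^{=j}\|_2^2\ge0$. Then $\sum_jb_j=\tilde EE[h^2q^4]\le Y$. Take expectations in (9). The diagonal terms contribute $2\cdot2^mY$, and the others are given by (6). So the expectation of (9) is at most $2\cdot4^mQ$, where
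$$
Q=2^{-m}Y+\sum_jE[\rho^j]\,b_j
$$
and $\rho$ is now the average of $m$ independent uniform signs.

Since $E\sum_{u\in J}r(\omega_u)=2^mY$, the Cauchy–Schwarz inequality bounds the right side of (8) below by $\lambda Y^2/(2Q)$. To obtain (7), it is therefore enough to show that
$$
Q\le pY/(200R). \tag{10}
$$

**Step 3: high degrees.** Put $\rho_0=1/(2L)$. By Hölder's inequality and (F1), every $g\in L^2(\mu)$ satisfies
$$
E[h(T_{\sqrt{\rho_0}}g)^2]\le p^{1-1/L}\|T_{\sqrt{\rho_0}}g\|_{2L}^2\le ep\,\|g\|_2^2.
$$
Two consequences follow. For polynomials $P$ of degree at most $j$,
$$
E[hP^2]\le ep\,(2L)^jE[P^2]. \tag{11}
$$
By passing to the adjoint operator, for all polynomials $P$,
$$
\|T_{\sqrt{\rho_0}}(hP)\|_2^2\le ep\,E[hP^2]. \tag{12}
$$
Both are inequalities between quadratic forms in the coefficients of $P$. Substituting $P=q^2$ in (12) and applying $\tilde E$ gives $\sum_j\rho_0^jb_j\le epY$.

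Split according to whether $|\rho|\le m^{-1/4}\rho_0$. Hoeffding's inequality then yields
$$
\sum_{j>k}E[|\rho|^j]\,b_j\le m^{-5s}\,epY+2e^{-\sqrt m/(8L^2)}\,Y. \tag{13}
$$

**Step 4: low degrees.** Let $g=\sum_{j\le k}f^{=j}$, whose coefficients are quadratic in $v$. Put $W=Eg^2=E[h\cdot q\cdot qg]$. Lagrange's identity and the hypothesis on $E[hzz^\top]$ give
$$
W^2\preceq E[hq^2]\,E[hq^2g^2]\preceq p|v|^2E[hq^2g^2].
$$
Hence $\tilde EW^2\le p\,\tilde EE[hq^2g^2]$. By (11) with $P=g^2$, followed by (F2),
$$
E[hg^4]\preceq ep\,(6L)^{2k}W^2.
$$
Take $\beta=ep^2(6L)^{2k}$ in the inequality $2q^2g^2\preceq\beta q^4+g^4/\beta$. The result is
$$
\tilde EW^2\le\tfrac12p\beta Y+\tfrac12\tilde EW^2.
$$
All polynomials used here have degree at most eight in $v$. Since $Y\ge\kappa_0p$, we conclude that
$$
\sum_{j\le k}b_j=\tilde EW\le(\tilde EW^2)^{1/2}\le(p\beta Y)^{1/2}\le\frac{2(6L)^k}{\sqrt{\kappa_0}}\,pY. \tag{14}
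$$

**Step 5: the constants.** Combining (13), (14) and $p\ge e^{-L}$ gives
$$
\frac Q{pY}\le e^L2^{-m}+em^{-5s}+2e^{L-\sqrt m/(8L^2)}+\frac{2(6L)^{20s}}{\sqrt{\kappa_0}}.
$$
We have $\sqrt m/(8L^2)\ge C_1^4s^4L^2/8$, while $\log R\le33s\log(C_1sL)$. For large $C_1$, each of the first three terms is therefore at most $1/(800R)$.

Finally, choose $C_0$ so that $\kappa_0(s,L)\ge\{1600(6L)^{20s}R\}^2$ for all $s,L\ge1$. The fourth term is then also at most $1/(800R)$. This proves (10). ∎

### A.4 Proof of Theorem 2

Let $P$ be the law of $X$, and let $P_M$ be the empirical law of the sample before replacement.

**Step 1: uniform convergence.** In a run of the weighting, let $a_t$, $z_t$ and $r_t$ denote $\bar a$, $z$ and $r$ in round $t$. Call the following functions the *tests* of the run:
$$
1,\qquad a_tz_{t,j}z_{t,l},\qquad a_tr_t.
$$
Each is bounded by $\Lambda^2$ in absolute value on all of $\mathbb R^N$.

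There are at most $2\Lambda^2$ rounds. Thus a linear combination $F$ of tests, from any run on any data, is specified by $(N\Lambda)^{O(1)}$ real parameters. Whether $F(x)>\theta$ can be decided with $(N\Lambda)^{O(1)}$ arithmetic operations and comparisons.

A class defined by $p'$ parameters and $t'$ such operations has VC dimension at most $4p'(t'+2)$ (Anthony and Bartlett 1999, Theorem 8.4). Hence, with probability at least $1-\delta$, the measures $P_M$ and $P$ differ by at most $\Delta/(N\Lambda^2)$ on all the sets $\{F>\theta\}$. Integrating over $\theta\in[0,\Lambda^2]$ gives
$$
P_MF_+\le PF_++\Delta/N \tag{15}
$$
whenever the coefficients of $F$ have $\ell_1$ norm at most one. We work on this event, which does not depend on $A$ or on the adversary.

**Step 2: a population version of $A$.** Fix $A$ and its run. Let $A_0\subseteq A$ consist of the indices that were not replaced. We claim that there is $h:\mathbb R^N\to[0,1]$ such that
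$$
\Big|P(hF)-\frac1M\sum_{i\in A_0}F(x_i)\Big|\le\frac\Delta N\qquad\text{for every test }F. \tag{16}
$$
As $h$ varies, the vectors $(P(hF))_F$ form a compact convex set. If the claim failed, separation would give a combination $F$ with $\ell_1$ norm one and
$$
\frac1M\sum_{i\in A_0}F(x_i)>\sup_hP(hF)+\frac\Delta N=PF_++\frac\Delta N.
$$
The left side is at most $P_MF_+$, which contradicts (15).

**Step 3: accounting.** Step 3 of the weighting, when applied in round $t$, removes weight $[r_t]_{a_t}/\Lambda^2$. Put
$$
c_t=|A|^{-1}\sum_{i\in A_0}a_t(x_i)r_t(x_i),
$$
and call such a round *clean* if $c_t\ge\frac12[r_t]_{a_t}$.

In the other applications of that step, at least half of the removed weight belongs to replaced points. These points have total weight at most $1/100$, so those applications remove at most $2/100$.

Let $\nu\le e^K$ be the density of the seed. For the clean rounds, define
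$$
h_t=e^{-K}\nu\cdot(ha_t)\circ\varphi,\qquad p=2\Delta e^{-K}\ge e^{-L}.
$$
These functions decrease and take values in $[0,1]$. The coordinates of $z_t\circ\varphi$ have degree at most $s$. We have $[z_tz_t^\top]_{a_t}\preceq I$ and $c_t\ge\kappa/2\ge2$, so (16) gives
$$
Eh_t\le p,\qquad E[h_t\,(z_tz_t^\top)\circ\varphi]\preceq pI,\qquad E[h_t\,r_t\circ\varphi]\ge pc_t/4\ge\kappa_0p.
$$
Each $h_t$ is followed, at the next clean round, by a function at most $h_t(1-r_t\circ\varphi/\Lambda^2)$. After the last clean round we append that function itself.

Proposition 1, with $\lambda=\Lambda^{-2}$, now shows that $\sum c_t/\Lambda^2\le1/25$ over the clean rounds. These rounds therefore remove at most $2/25$ in Step 3. With Lemma 1, the total loss is at most $1/10+2/100+2/25<1/2$. ∎

### A.5 Proof of Theorem 3

With probability at least $1-\delta$, three events hold together:

- the conclusion of Theorem 2;
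- at most $2\eta M$ of the original observations fall outside the event in (1);
- every halfspace has true error within $\eta$ of its error on the original sample.

The last two follow from Hoeffding's inequality and the VC inequality.

On these events $w^*$ has at most $3\eta M<\Delta M/(128\kappa)$ faults. By Theorems 1 and 2, the procedure returns some $\hat w$. This vector misclassifies at most $(\Delta+3\eta)M$ of the original observations, so its true error is at most $\Delta+4\eta$. By (2), this is the stated bound.

There are $O(N^2\log(2B))$ cuts. Each needs at most $2\Lambda^2$ semidefinite programs of size $N^{O(1)}$, which gives the running time. ∎

### A.6 Proofs of Corollaries 1 and 2

For Corollary 1, use as features the $N\le(n+1)^d$ Walsh or orthonormal Hermite polynomials of degree at most $d$. They form a $(d,K)$-source.

On the cube, the vectors that represent a given classifier with margin one form a nonempty polyhedron with a vertex. Cramer's rule and Hadamard's inequality bound the norm of that vertex by $N^N$. So (1) holds with $B=N^N$.

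In the Gaussian case, normalize the target polynomial $P$ so that $EP^2=1$. The inequality of Carbery and Wright (2001) states that $\Pr(|P|\le\theta)\le Cd\,\theta^{1/d}$. Together with $E|X|^2=N$, it gives (1), after rescaling, with $B=\max\{\sqrt{2N/\eta},(Cd/\eta)^d\}$. In both cases Theorem 3 applies.

For Corollary 2, take $B=N^N$. Run the procedure successively with
$$
\Delta_j=2^j\varepsilon,\qquad\kappa_j=8\kappa_0\big(d,K+\log(e/\Delta_j)\big),\qquad j=0,1,\dots,
$$
until it rejects or returns a classifier. If $\Delta_j$ exceeds one, return a constant classifier.

A classifier returned at stage $j$ has training error below $\Delta_j$. If $j\ge1$, the previous stage declared no fit. Theorem 1 then gives
$$
\frac{\Delta_{j-1}}{128\kappa_{j-1}}\le\mathrm{opt}<2\Delta_{j-1}.
$$
The first inequality bounds the error by $256\kappa_{j-1}\mathrm{opt}$, and the second bounds $\kappa_{j-1}$ as required. Theorem 2 and a union bound over the stages control the probability of rejection. ∎

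### A.7 Proof of Proposition 2

Dinur and Steurer (2014) give a polynomial time reduction from 3SAT to approximating the minimum hitting set within a factor that tends to infinity. Let it produce instances of size at most $v^a$, where $a$ is an integer, and put $d=2a$.

Given an instance on $N$ elements, form labelled points $x_1,\dots,x_n\in\{0,1\}^N$. They are the unit vectors, labelled $-1$, and the indicator vectors of the sets, labelled $+1$.

A minimum hitting set $\mathcal H$ gives a halfspace with $|\mathcal H|$ errors: use weight $N+1$ on $\mathcal H$ and $-1$ elsewhere. Conversely, a vector $w$ with $t$ errors gives a hitting set of size at most $t$. Take $\{i:w_i\ge0\}$ and add one element from each misclassified set.

Put $m=d\lceil n^{1/d}\rceil$, and choose distinct subsets $S_1,\dots,S_n$ of $\{1,\dots,m\}$, each of size $d$. For $b$ uniform on $\{0,1\}^m$, put $\chi_j=\prod_{i\in S_j}b_i$ and
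$$
X=\Big(\sum_j\chi_jx_j,\ \ \big(\textstyle\sum_ib_i-d\big)^2+\big(1-\sum_j\chi_j\big)^2\Big).
$$
This is a $(2d,0)$-source. When $b$ is the indicator of $S_j$, we have $X=(x_j,0)$, and we give it the label of $x_j$. For all other $b$, the last coordinate is at least one, and we give the label $+1$.

Extend the halfspace of $\mathcal H$ by a large last weight, and take the result as the target. It satisfies (1) with $B$ polynomial in $n$. It disagrees with our labels with probability $|\mathcal H|2^{-m}$. By Markov's inequality, our sample is contaminated at rate at most $\eta=2|\mathcal H|2^{-m}$ with probability at least $1/2$.

Suppose a learner has error at most $c\eta$. With probability at least $1/4$, its output misclassifies at most $(2c+1)|\mathcal H|$ of the points $x_j$. Trying every value of $|\mathcal H|$ and repeating gives a constant factor approximation in time $2^{O(m)}n^{O(1)}=2^{O(\sqrt v)}$. This contradicts the assumption. ∎

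## References

Anthony M, Bartlett PL (1999) *Neural Network Learning: Theoretical Foundations*. Cambridge University Press.

Awasthi P, Balcan MF, Long PM (2017) The power of localization for efficiently learning linear separators with noise. *J ACM* 63.

Barak B, Brandão F, Harrow A, Kelner J, Steurer D, Zhou Y (2012) Hypercontractivity, sum-of-squares proofs, and their applications. *STOC*.

Blum A, Frieze A, Kannan R, Vempala S (1998) A polynomial-time algorithm for learning noisy linear threshold functions. *Algorithmica* 22.

Bshouty N, Eiron N, Kushilevitz E (2002) PAC learning with nasty noise. *Theoret Comput Sci* 288.

Carbery A, Wright J (2001) Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$. *Math Res Lett* 8.

Chandrasekaran G, Klivans A, Stavropoulos K, Vasilyan A (2026) A fully polynomial-time algorithm for robustly learning halfspaces over the hypercube.

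Chen S, Koehler F, Moitra A, Yau M (2020) Classification under misspecification: halfspaces, generalized linear models, and connections to evolvability. arXiv:2006.04787.

Cohen E (1997) Learning noisy perceptrons by a perceptron in polynomial time. *FOCS*.

Daniely A (2016) Complexity theoretic limitations on learning halfspaces. *STOC*.

Diakonikolas I, Iakovidis G, Ma M (2026) Near-optimal robust learning of halfspaces over the hypercube. arXiv:2612.31815.

Diakonikolas I, Kamath G, Kane D, Li J, Moitra A, Stewart A (2016) Robust estimators in high dimensions without the computational intractability. *FOCS*.

Diakonikolas I, Kane D, Kontonis V, Liu S, Zarifis N (2024) Super non-singular decompositions of polynomials and their application to robustly learning low-degree PTFs. arXiv:2404.00529.

Diakonikolas I, Kane D, Ma M (2026) Robust learning of multi-index models under logconcave distributions via weak partial learners. arXiv:2610.41961.

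Diakonikolas I, Kane D, Stewart A (2018) Learning geometric concepts with nasty noise. *STOC*.

Dinur I, Steurer D (2014) Analytical approach to parallel repetition. *STOC*.

Dunagan J, Vempala S (2004) Optimal outlier removal in high-dimensional spaces. *J Comput Syst Sci* 68.

Hopkins S, Li J (2018) Mixture models, robustness, and sum of squares proofs. *STOC*.

Kearns M, Li M (1993) Learning in the presence of malicious errors. *SIAM J Comput* 22.

Klivans A, Long P, Servedio R (2009) Learning halfspaces with malicious noise. *J Mach Learn Res* 10.

Kothari P, Steinhardt J, Steurer D (2018) Robust moment estimation and improved clustering via sum of squares. *STOC*.

O'Donnell R (2014) *Analysis of Boolean Functions*. Cambridge University Press.

Peres Y (2004) Noise stability of weighted majority. arXiv:math/0412377.

Reingold O, Trevisan L, Tulsiani M, Vadhan S (2008) Dense subsets of pseudorandom sets. *FOCS*.

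Slot L, Tiegel S, Wiedmer M (2024) Testably learning polynomial threshold functions. arXiv:2406.06106.

Zheng Z (2026) Proper agnostic learning of affine halfspaces under log-concave marginals. arXiv:2611.04344.
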